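\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,slashed,cite}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
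\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\dS}{\mathrm{dS}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\begin{center}
{\LARGE Nonlinear stability of de Sitter spacetime\\[2mm] under the backreaction of a Dirac field}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the semiclassical Einstein equation in four dimensions, sourced by the renormalized stress-energy tensor of a Dirac field of arbitrary mass. It is shown that all smooth Hadamard data close to de Sitter spacetime and the Bunch--Davies state have a unique, future complete development, in which metric and two-point function locally return to the de Sitter solution at an exponential rate. No symmetry, analyticity, cut-off or reduction of order is imposed. Apart from the non-vanishing of one coupling, the only hypothesis is the stability of the homogeneous linear modes. We verify it for every mass when the curvature-squared couplings are positive and the backreaction is weak.
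\end{abstract}

\section{Introduction}

Locally covariant quantum field theory \cite{BFV} has clarified what the source of the semiclassical Einstein equation is. A conserved stress-energy tensor for the scalar field was constructed by Hollands and Wald \cite{HW}. The Dirac field was treated by Sanders \cite{Sanders}, by Dappiaggi, Hack and Pinamonti \cite{DHP}, and by Zahn \cite{Zahn}, who identified the remaining ambiguity as four conserved curvature tensors. A main motivation for this work was the study of backreaction.

Much less is known about the solutions of the equation. The existence theorems we are aware of concern cosmological \cite{PS,MPS,GS} or static \cite{SandersStatic} spacetimes, or other very special configurations, see the review \cite{Review}. Well-posedness for general data was conjectured in \cite{JKMS}. The linearization at Minkowski space was studied by Horowitz \cite{Horowitz}, and recently by Galanda, Meda, Murro, Pinamonti and Schmid \cite{GMMPS}, who prove well-posedness and instability of the linear problem for a scalar field.

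A basic global question is whether de Sitter spacetime survives backreaction. Its classical stability is a theorem of Friedrich \cite{Friedrich}. It has repeatedly been suggested that particle creation destroys it \cite{Mottola,Polyakov}. The semiclassical results in its favor are restricted to isotropic perturbations \cite{PRV} or to the linearized equation with conformal matter \cite{FPRV}, see also \cite{AMM}. Already at the linear level, the answer depends on the curvature-squared couplings \cite{GKNN}.

Here we prove a semiclassical counterpart of Friedrich's theorem, for the expanding flat patch and a Dirac field of any mass. We show that stability of the spatially homogeneous linear modes implies nonlinear stability under all small smooth perturbations of the metric and the state (Theorem~\ref{thm:main}). We verify this mode stability in an open range of couplings (Theorem~\ref{thm:modes}), and we construct inhomogeneous data to which the result applies (Proposition~\ref{prop:data}). No local existence theory is assumed. For couplings that admit growing modes, such as the familiar runaways, we make no nonlinear claim.

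There are three obstacles. First, the Hadamard expansion uses two derivatives of the metric for each derivative that it gains, which is too many for a Nash--Moser scheme. We obtain tame estimates by differentiating only along the light cone, with a variant of Klainerman's vector field method \cite{Klainerman} in normal coordinates. Second, the linearized equation is nonlocal, with a principal part $\Box^2\log\Box$ that has double characteristics. On a curved background, terms of lower dimension are more singular on the light cone than this principal part. We show that they are all removed by a nonlocal gauge condition. The separate treatment of a scalar part is modelled on the work of Noakes on classical higher derivative gravity \cite{Noakes}. Third, the logarithm must be inverted, as was done for cosmological spacetimes in \cite{MPS}. Without symmetry, we achieve this by comparison with the unitary Dirac evolution. The global scheme, which combines estimates of large exponential growth with a model operator at late times in a Nash--Moser iteration, follows Hintz and Vasy \cite{HV}.

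Section~\ref{sec:ivp} contains the setting and the results. The two-point function is estimated in Section~\ref{sec:twopoint}, and the linearized equation is solved in Section~\ref{sec:linear}. The theorems are proved in Section~\ref{sec:stability}. Appendix~\ref{app:normal} deals with normal coordinates and Appendix~\ref{app:data} with the construction of data.

\subsection{Notation and Conventions}

The signature is $(-,+,+,+)$ and the Hubble constant is one. Points are written $x=(t,\x)\in\R\times\R^3$, and $\del$ stands for any of $\del_t,\del_i$. Metrics are taken in the Gaussian gauge
\begin{equation}\label{eq:metric}
 g=-dt^2+e^{2t}q_{ij}(t,\x)\,dx^idx^j,
\end{equation}
so that $q=1$ is de Sitter spacetime. A symmetric tensor $h$ with $h_{0a}=0$ is called \emph{Gaussian} and is identified with a variation of $q$. Components of tensors refer to the frame $(\del_t,e^{-t}\del_i)$, whose members we call the \emph{frame derivatives}. Spinors refer to the orthonormal frame $e_a=(\del_t,e^{-t}q^{-1/2}\del_\x)$. We write $(\dv h)_b\doteq\nabla^ah_{ab}$.

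The map $\iota_x(s,\y)\doteq(t+s,\x+e^{-t}\y)$ preserves the form \eqref{eq:metric}. By \emph{Hubble units at $x$} we mean the pull-back by $\iota_x$. Finally, $\zeta:\R\to[0,1]$ is a smooth function which vanishes on $(-\infty,\frac12]$ and equals one on $[1,\infty)$.

\section{The initial value problem}\label{sec:ivp}

We consider a Dirac field of mass $m\in\R$ in a Hadamard state $\omega$, and the equation
\begin{equation}\label{eq:sce}
 \cE_{ab}\doteq G_{ab}+\Lambda g_{ab}+\alpha B_{ab}+\beta I_{ab}-\kappa\,\omega(T_{ab})=0,\qquad \kappa=8\pi G\hbar>0 .
\end{equation}
Here $B$ is the multiple of the Bach tensor whose linearization at Minkowski space is $\frac12\Box^2$ on transverse traceless tensors. With $\cR$ the scalar curvature,
\[
 I_{ab}\doteq\cP_{ab}\cR+\cR R_{ab}-\tfrac14\cR^2g_{ab},\qquad \cP_{ab}\doteq g_{ab}\Box-\nabla_a\nabla_b .
\]
Let $W^+(x,y)\doteq\omega(\psi(x)\psi^+(y))$ and $W^-(x,y)\doteq-\omega(\psi^+(y)\psi(x))$, so that $W^+-W^-=iS$ with $S$ the causal propagator. We use the following known facts.
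\begin{enumerate}
\item The Hadamard property propagates from a neighborhood of a Cauchy surface. It is equivalent to the condition that the wave front set of $W^\pm$ consists of null related pairs of covectors of positive, respectively negative, frequency. Locally, $W^\pm$ then differs by a smooth kernel from the Hadamard parametrix, which is a bisolution up to smooth terms. This also holds for a variable mass \cite{SV}, \cite[Sec.~3]{Zahn}.
\item The tensor $T_{ab}$ is locally covariant and conserved, and scales homogeneously up to a logarithm times a curvature polynomial. Its expectation value is the classical bilinear expression, applied to the above smooth kernel on the diagonal, plus a polynomial in curvature and mass \cite{DHP}, \cite[Sec.~4.2]{Zahn}. We fix a parity invariant choice without a term $\Box\cR$ in the trace anomaly. Other choices only redefine the constants in \eqref{eq:sce}.
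\item To the future of its support, a variation $h$ of the metric acts on the field by the commutator with $\frac12\int h^{ab}T_{ab}$ \cite{Sanders}. On solutions, $T_{ab}$ is a multiple of $\psi^+\gamma_{(a}\overleftrightarrow\nabla_{b)}\psi$.
\item There is a de Sitter invariant Hadamard state, the Bunch--Davies state \cite{AL}.
\end{enumerate}
By invariance, $\omega(T_{ab})$ is a constant multiple of $g_{ab}$ in the Bunch--Davies state. We choose $\Lambda$ such that this state and $q=1$ solve \eqref{eq:sce}.

It is convenient to use the parametrix of the metric $\hat g_x\doteq e^{2(t_x-t)}g$, for which the mass is $me^{t-t_x}$. We introduce the normal coordinates $y=\exp_x(v^ae_a)$ of $\hat g_x$ and set
\[
 \sigma\doteq\tfrac12v^av_a,\qquad R\doteq1-v^0,\qquad \rho\doteq e^{-t_x}R .
\]
For $q$ near $1$ they exist on the region $R\ge\frac12$, $|\mathbf v|\le4R$, $\rho\le5$, and there $R$ is comparable to $e^{t_x-t_y}$, see Proposition~\ref{prop:normal}. In the radially parallel frame, and with the conformal weights removed, the truncated parametrix is
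\begin{equation}\label{eq:hadamard}
 H_k^\pm=u\,\slashed v\,\sigma_\pm^{-2}+b\,\sigma_\pm^{-1}+c\log\sigma_\pm,\qquad\sigma_\pm\doteq\sigma\mp i0\,v^0 .
\end{equation}
The functions $u,b,c$ are obtained by integrating transport equations along rays. Here $u=u_0+O(v^2)$ is scalar and $b=b_0m+O(v)$, with numbers $u_0,b_0$. We truncate at an order for which
\[
 w^\pm_k\doteq W^\pm-\chi H_k^\pm,\qquad \chi\doteq\zeta(3-|\mathbf v|/R),
\]
is $C^k$. The restriction of $w_k^+$ to $t_x=t_y=t$ is denoted by $r_k(t)$.

The Hadamard condition involves all time derivatives of the metric, so initial data obey infinitely many compatibility conditions \cite{JKMS}. We encode these as follows.

\begin{definition}
A \emph{datum} is a smooth metric \eqref{eq:metric} on $[-2,0]\times\R^3$, with $q$ near $1$, together with a Hadamard state, such that $\cE$ vanishes to infinite order at $t=0$ and
\[
 \mathrm{dist}_k\doteq\|q-1\|_{C^k}+\sum_{j\le k}\|r_j(-1)-r^\dS_j(-1)\|_{C^j(\R^6)}<\infty\qquad\text{for all }k .
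\]
\end{definition}

In particular, a solution on the slab is a datum if these norms are finite. No decay at spatial infinity is required, and the state need not be pure or quasi-free.

Let $L$ be the linearization of $g\mapsto\cE(g)$, with the state held fixed in the past. At the de Sitter solution, $L(e^{zt}h)$ is defined for constant symmetric matrices $h$ and $\operatorname{Re}z>-2$, see Section~\ref{sec:estE}. By symmetry, its spatial part is $p_2(z)e^{zt}h$ if $h$ is traceless, and $p_0(z)e^{zt}h$ if $h$ is a multiple of the identity. Both functions vanish at $z=0$, which corresponds to a linear change of coordinates.

\begin{definition}
The parameters are \emph{mode stable} if $\beta\neq0$ and neither $p_0(z)/z$ nor $p_2(z)/z$ has a zero with $\operatorname{Re}z\ge0$.
\end{definition}

\begin{theorem}\label{thm:main}
Assume mode stability. There is $\delta>0$, and for each $\eps>0$ there are $k_0$ and $\eps_1>0$, such that the following holds for every datum with $\mathrm{dist}_{k_0}\le\eps_1$.
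\begin{enumerate}
\item The datum extends to a smooth metric \eqref{eq:metric} and a Hadamard state on $[-2,\infty)\times\R^3$ which solve \eqref{eq:sce} for $t\ge0$. Any such extension to a finite time interval, with all derivatives of $q$ bounded, agrees with this one.
\item One has $|q-1|\le\eps$, and there is a smooth $q_\infty(\x)$ with $|\del^k(q-q_\infty)|\le C_ke^{-\delta t}$ for all $k$. The spacetime is future causally geodesically complete.
\item For each $\x$, the pull-back of the solution by
\[
 (t,\y)\mapsto\big(t+s,\ \x+e^{-s}q_\infty(\x)^{-1/2}\y\big)
\]
tends to the de Sitter solution as $s\to\infty$. For all $k$, its $q-1$ and $r_k-r_k^\dS$ are $O(e^{-\delta s})$ in $C^k$ on compact sets.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:modes}
For all $m\in\R$ and $\alpha,\beta>0$ there is $\kappa_0>0$ such that mode stability holds for $0<\kappa<\kappa_0$.
\end{theorem}

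\begin{remark}
A zero of $p_0$ or $p_2$ with positive real part yields an exponentially growing linear perturbation which is not pure gauge. Hence, apart from the borderline cases of imaginary zeros and $\beta=0$, Theorem~\ref{thm:main} covers all parameters for which de Sitter spacetime is linearly stable.
\end{remark}

The compatibility conditions leave room for gravitational waves.

\begin{proposition}\label{prop:data}
Assume mode stability. Take finitely many pairwise non-parallel $\kk\in\mathbb Z^3\setminus\{0\}$, with symmetric traceless matrices $e_\kk\neq0$ transverse to $\kk$. There is a linearized solution $h=\sum y_\kk(t)\cos(\kk\cdot\x)e_\kk$ on $t\ge1$ in which no $y_\kk$ vanishes identically, and which has the following property. For each $k$ there are exact solutions on $t\ge1$ with $q=1+\eps h+o(\eps)$ in $C^k$ on bounded time intervals. Their restrictions to $1\le t\le3$, pulled back by $\iota_{(3,0)}$, are data with $\mathrm{dist}_k\to0$ as $\eps\to0$.
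\end{proposition}

\section{The two-point function}\label{sec:twopoint}

\subsection{Admissible metrics}

We fix a set of data on which every $\mathrm{dist}_k$ is bounded. The rate $\delta\in(0,\frac14)$ is chosen in Section~\ref{sec:modes}. We then take a large integer $n$, an integer $d\gg n$, and a small $\eps_0$. The order $n$ will be lowered a fixed number of times without comment. For variations of $q$ and for sources we use, respectively,
\[
 \|h\|_k\doteq\sup|\del^{\le k}h|+\sup e^{\delta t}|\del^{\le k}\del_th|,\qquad
 |f|_k\doteq\sup_{t\ge0}e^{\delta t}|\del^{\le k}f| .
\]

\begin{definition}
Let a sequence $(A_k)$ be given, and let $\theta\ge1$. A metric is \emph{$\theta$-admissible} if it agrees with one of the data for $t\le-\frac12$ and satisfies
\[
 \|q-1\|_d\le\eps_0,\qquad\|q-1\|_{d+k}\le A_k\theta^k\quad\text{for all }k .
\]
It is equipped with the state determined by the datum.
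\end{definition}

From now on $g$ is $\theta$-admissible. Constants never depend on $\theta$, and exponents $C$ depend neither on the order $k$ nor on $(A_k)$. We take $\eps_0$ so small that it may be doubled. We write $f\preceq\nu$ if $|f|_k\le C_k\nu\theta^k$ for all $k$, and likewise for metric perturbations with the norms $\|\cdot\|_k$.

\begin{definition}
A function on $t\ge0$ is \emph{regular} if $|\del^kf|\le C_k\theta^{k+C}e^{Ct}$ for all $k$. A function $a(x,v)$ on $t_x\ge0$, $|\mathbf v|\le2R$ is an \emph{amplitude} if
\begin{enumerate}
\item[(i)] its frame derivatives in $x$ and its derivatives in $v$, up to order $n$, are $O(R^C)$;
\item[(ii)] $\del_v^{\le n}a$ is regular in $x$, uniformly in $v$.
\end{enumerate}
A \emph{coefficient} is an amplitude which does not depend on $v$.
\end{definition}

By \emph{interpolation} we mean the inequality $\|f\|_{C^k}\le C\|f\|_{C^0}^{1-k/K}\|f\|_{C^K}^{k/K}$ with $K\gg k$. For a regular function, it turns a bound by powers of $\theta$ and $e^t$ into the same bound for $\theta^{-k}\del^kf$, up to an arbitrarily small power of $\theta e^t$.

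Let us call $a(x,v)$ a \emph{symbol} if $|\del_x^k(R\del_v)^la|\le C_{kl}\theta^{(k+l-d+5)_+}$, and put $M_{\mu\nu}\doteq v_\mu\del_\nu-v_\nu\del_\mu$. The following is proved in Appendix~\ref{app:normal}.

\begin{proposition}\label{prop:normal}
\begin{enumerate}
\item[(a)] The point $y=\exp_xv$ is given by
\[
 (e^{-t_y},\y)=\big(\rho,\ \x+e^{-t_x}q^{-1/2}(x)\mathbf v\big)+\rho^{1+\delta}a,
\]
with a symbol $a$ that vanishes to second order at $v=0$. In particular, at fixed $v$,
\begin{equation}\label{eq:J}
 \del(t_y,\y)/\del(t_x,\x)=1+\rho^\delta a',
\end{equation}
with a symbol $a'$ that vanishes at $v=0$.
\item[(b)] In the radially parallel frame, the Dirac operator of $\hat g_x$ is
\begin{equation}\label{eq:Dx}
 D_x=-\slashed\del_v+m/R+\rho^\delta R^{-1}\big(a^{\mu\nu}M_{\mu\nu}+a''\big),
\end{equation}
with symbols $a^{\mu\nu},a''$. Up to order $d-5$, the derivatives of $a$, $a^{\mu\nu}$ and $a''$ are $O(\eps_0)$.
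\item[(c)] An amplitude that vanishes on $\{\sigma=0\}$ is $\sigma$ times an amplitude, and division is a bounded linear operation. If it vanishes only on the past light cone, this holds on the solid past cone.
\end{enumerate}
\end{proposition}

\subsection{Loss of memory}

The expansion dilutes the particles created at earlier times. To express this, write $q_{s,\x}\doteq q\circ\iota_{(s,\x)}$ and abbreviate $w^\pm=w^\pm_n$, $r=r_n$.

\begin{proposition}\label{prop:memory}
The value $\cE(x)$ has the form
\begin{equation}\label{eq:memory}
 \Phi(q_{t,\x})+\int_{-1}^te^{-3(t-s)}\,\Phi_{t-s}(q_{s,\x})\,ds+e^{-3t}\,\Phi'_x(q).
\end{equation}
So has $r(t)$, in Hubble units at $x$, as a $C^n$ function on a bounded set. The functionals $\Phi_\tau$ are universal and depend only on the restriction of their argument to the product of $[-1,\tau+1]$ with a fixed ball. At admissible metrics, they and their first three derivatives with respect to the $C^{d-1}$ norm are $O((1+\tau)^3)$. The functional $\Phi$ behaves like $\Phi_0$. The functional $\Phi'_x$ is linear in $r(-1)$ and obeys the same bounds with $\tau=t+1$. Moreover, $w^\pm$ satisfies condition (i) for amplitudes.
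\end{proposition}

\begin{proof}
Apply the Dirac operator to $\chi H_n^\pm$ in either variable. The result is a finite sum of poles and logarithms in $\sigma$, whose prefactors depend smoothly on $q$, with a finite loss of derivatives. For every smooth metric this sum is $C^{n-1}$, so the prefactors are divisible by the corresponding powers of $\sigma$. By Proposition~\ref{prop:normal}(c), the sum depends smoothly on $q$ as a $C^n$ function, and its norm is $O(R^C)$.

After multiplication of spinors by $(e^{3t}\sqrt{\det q})^{1/2}$, the Dirac equation reads $i\del_t\psi=\mathsf H\psi$, with
\[
 \mathsf H=-\tfrac i2e^{-t}\{a^j(q),\del_j\}+b+m\mathsf M .
\]
All matrices are hermitian, $\mathsf M$ is constant, and $b$ is linear in $\del_tq$ and $e^{-t}\del_iq$. Let $U(t,s)$ be the unitary evolution and $\tilde r(t)$ the operator on $L^2(\R^3)$ that corresponds to $r(t)$. Duhamel's formula gives
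\[
 \tilde r(t)=U(t,-1)\tilde r(-1)U(-1,t)+\int_{-1}^tU(t,s)\,\tilde e(s)\,U(s,t)\,ds .
\]
The source $\tilde e(s)$ is built from the sums above at equal times. In Hubble units at time $s$ it is a universal smooth functional of the nearby metric, with a kernel bounded in $C^n$.

Pass to these units, so that $s=0$. The kernel of $U(\tau,0)\tilde eU(0,\tau)$ solves a symmetric hyperbolic system on $\R^6$. Its speeds are $O(e^{-\tau})$, its zeroth order part is skew up to integrable terms, and the spatial derivatives of all its coefficients are integrable in $\tau$. Hence signals travel a bounded distance, and local Sobolev norms remain bounded for all $\tau$. A variation of $q$ produces a source with one more derivative of the solution. It thus costs one derivative and at most a factor $1+\tau$. Undoing the rescaling of the spinors yields the factor $e^{-3\tau}$. This proves \eqref{eq:memory} for $r$, and shows that the frame derivatives of $r(t)$ are bounded on all of $\R^6$.

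Time derivatives of $w^+$ are expressed through $r$ by the Dirac equation. Furthermore, $\cE(x)$ is linear in the first jet of $w^+$ at $(x,x)$, up to a smooth function of a finite jet of $q_{t,\x}$. This gives \eqref{eq:memory} for $\cE$.

Finally, $w^+=w^-$ at equal times, since $w^+-w^-$ is continuous and causally supported. Solving the Dirac equation in $y$ from $t_y=t_x$, over a time of order $1+|\log R|$, gives (i).
\end{proof}

\begin{remark}\label{rem:local}
Higher norms of $q$ need only be bounded, not small, so the proposition holds for every $n$ if all $\|q-1\|_k$ are finite. On compact sets, the proof shows that $w^\pm$ depends smoothly on the metric (Gaussian or not), the mass and the initial value of $r$, with bounds involving finitely many derivatives. In particular, $L$ is defined on all symmetric tensors that vanish in the past.
\end{remark}

\subsection{Regularity along the light cone}

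\begin{proposition}\label{prop:regular}
The remainders $w^\pm$ are amplitudes. In particular, $\cE(g)$ is regular.
\end{proposition}

\begin{proof}
We consider kernels as functions of $y=\exp_xv$ with parameter $x$. By conjugation, we may treat them as spinors in $y$. Let $Z$ range over the derivatives $\del_x$ at fixed $v$ and the generators $M_{\mu\nu}$, the latter completed by their spin parts so that they commute with $\slashed\del_v$. If $D_xu=0$, then \eqref{eq:Dx} gives the closed system
\begin{equation}\label{eq:commuted}
 D_xZ^Iu=R^{-1}\sum_{|J|\le|I|}c_{IJ}Z^Ju .
\end{equation}
Together with $n$ derivatives $R\del_v$, the $c_{IJ}$ are $O(\rho^\delta)$ for $|J|=|I|$ and $O(\theta^{|I|-|J|})$ otherwise.

Rescale a slab $R\sim2^i$ to unit size and apply the energy estimate in $H^{-5}$. Across the slab, the derivatives of order $k$ grow by at most $\exp(C+C_k\rho^\delta)$, apart from sources of lower order. There are $O(1+t_x)$ slabs, and the sum of $\rho^\delta$ over them is bounded. By induction on $k$, bounds $O(\theta^{|I|})$ for $Z^Iu$ on one slice $v^0=\mathrm{const}$ therefore imply bounds $O(\theta^{|I|}e^{Ct_x})$ in its domain of dependence, with $C$ independent of $I$.

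The Green function supported in the past of $x$ satisfies \eqref{eq:commuted} with additional sources that are constant multiples of $\delta^4(v)$. Hence $Z^IS=O(\theta^{|I|}e^{Ct_x})$ for $v^0<0$, even in $H^{-2}$.

Next we estimate $W^+$ for $y$ near $t=-1$, where the metric and the state do not depend on $\theta$. Let $\Pi$ be a pseudodifferential convolution operator of order zero in $y$, with a kernel of small support. We choose it microlocally equal to one near the null covectors of positive frequency and to zero near those of negative frequency. Then
\[
 W^+=i\Pi S+\big((1-\Pi)W^++\Pi W^-\big).
\]
By the wave front condition, the bracket is smooth when $x$ is also near $t=-1$, with bounds given by the $\mathrm{dist}_k$. It solves the Dirac equation in $x$. By the usual energy estimates, its derivatives $\del_x^k\del_y^l$ are thus $O(\theta^{k+C}e^{Ct_x})$.

For such $y$, the $Z$ are of the form $Y\cdot\del_y$ or $\del_x+Y\cdot\del_y$, up to zeroth order terms, with symbols $Y$. The kernel of a $j$-fold commutator with $\Pi$ is a sum of terms in which $l$ derivatives of the kernel of $\Pi$ are multiplied by $l$ differences $Y'(y)-Y'(y')$, where the $Y'$ are derivatives of $Y$. Each term is thus a convolution kernel of order zero times a function of $C^n$ norm $O(\theta^j)$. Expanding this function in a Fourier series, we see that the commutator has norm $O(\theta^j)$ on $H^{-2}_{\mathrm{loc}}(\R^4)$. So
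\begin{equation}\label{eq:ZW}
 Z^IW^+=O(\theta^{|I|+C}e^{Ct_x})
\end{equation}
in $H^{-2}$ near $t_y=-1$, and by \eqref{eq:commuted} in $H^{-5}$ on a slice. The lateral boundary $|\mathbf v|=4R$ is spacelike and ingoing towards the future. Hence \eqref{eq:ZW} propagates to the whole region, slightly shrunk. The same argument applies to $W^-$.

The derivatives $\del_x^k$ act only on the functions $u,b,c$ in \eqref{eq:hadamard}. Thus $\del_x^Kw^\pm=O(M\theta^K)$ in $H^{-5}_v$, with $M=\theta^Ce^{Ct_x}$. By Proposition~\ref{prop:memory}, also $w^\pm=O(M)$ in $C^n_v$. Localize in $v$, and let $w_\mu$ be the part of dyadic frequency $\mu$. Then $|w_\mu|\le CM\mu^{-n}$ and $|\del_x^Kw_\mu|\le C_KM\theta^K\mu^7$. Interpolation gives $|\del_x^kw_\mu|\le C_kM\theta^k\mu^{-n+1/2}$. Summing over $\mu$ proves (ii).
\end{proof}

The difference $w^+-w^-$ vanishes to high order on the cone, so it can be absorbed in the logarithmic term. The rest of $w^\pm$ can be absorbed in $b$ as a multiple of $\sigma$. Hence, \emph{for $v^0<0$, the functions $W^\pm$ themselves have the form \eqref{eq:hadamard}, with amplitudes $u,b,c$}.

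\subsection{Estimates for the equation}\label{sec:estE}

A constant $q$ describes de Sitter spacetime. Applying \eqref{eq:memory} to its Bunch--Davies state and moving the initial time to $-\infty$, we find
\begin{equation}\label{eq:constant}
 \Phi(q)+\int_0^\infty e^{-3\tau}\Phi_\tau(q)\,d\tau=0\qquad\text{for constant }q .
\end{equation}
With this initial time, the linearization of \eqref{eq:memory} at $q$ in homogeneous directions $h(t)$ is a causal convolution operator $\cN_q$. It annihilates constants and satisfies
\[
 |\cN_qh(t)|\le C\sup_{s\le t+1}e^{-2(t-s)}|\del_t^{\le d}h(s)| .
\]
By covariance, its spatial part has the Laplace multipliers $p_2$ and $p_0$ on the traceless and the trace part with respect to $q$. In particular, these are holomorphic for $\operatorname{Re}z>-2$. For an admissible metric, let $q_\infty(\x)\doteq\lim_{t\to\infty}q(t,\x)$, and let $\cN$ act at each fixed $\x$ as $\cN_{q_\infty(\x)}$.

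\begin{proposition}\label{prop:tame}
Let $h$ be Gaussian and vanish for $t\le-\frac12$.
\begin{enumerate}
\item[(a)] $|Lh|_0\le C\|h\|_d$. For small $\|h\|_d$, also $|\cE(g+h)-\cE(g)-Lh|_0\le C\|h\|_d^2$.
\item[(b)] $\cE(g)\preceq\theta^C$. If $h\preceq1$, then $Lh\preceq\theta^C$.
\item[(c)] If $h\preceq1$ is supported in $t\ge t_*$, then $(L-\cN)h\preceq\theta^Ce^{-\delta t_*/2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
In $C^{d-1}$, on the domain of $\Phi_\tau$,
\[
 q_{s,\x}-q(s+\cdot,\x)=O(e^{-s}),\qquad q(s+\cdot,\x)-q_\infty(\x)=O(e^{-\delta s}),
\]
and similarly for $h$. Differentiate \eqref{eq:memory} once or twice in the direction $h$. Subtract the corresponding derivative of \eqref{eq:constant} at $q_\infty(\x)$ in the direction $h_\infty(\x)$. The result is $O(e^{-\delta t})$, which proves (a).

Taylor expansion at $q_\infty(\x)$ shows that $\cE(g)-\cN(\zeta(t)(q-q_\infty))$ is $O(e^{-2\delta t})$. It is regular, so it is $\preceq\theta^C$ by interpolation. The subtracted convolution is clearly $\preceq\theta^C$. This is the first claim of (b).

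For the second, let $\Delta_\eps$ be the difference quotient of $\cE$ in the direction $h$, with $\eps\le\theta^{-C}$. By what we have shown, $|\Delta_\eps-\Delta_{\eps/2}|_0\le C\eps\theta^C$ and $|\Delta_\eps|_K\le C_K\eps^{-1}\theta^{K+C}$. Interpolation with $K=4k$ gives $\Delta_\eps-\Delta_{\eps/2}\preceq\eps^{1/2}\theta^C$, and we sum over dyadic $\eps$.

In (c), the $C^d$ norm of $h$ is at most $Ce^{-\delta t_*}\|h\|_d$. Replacing $q_{s,\x}$ by $q_\infty(\x)$ and $h_{s,\x}$ by $h(s+\cdot,\x)$ in the derivative of \eqref{eq:memory} gives $|(L-\cN)h|_0\le Ce^{-\delta t_*}\|h\|_d$. Now interpolate with (b).
\end{proof}

\section{The linearized equation}\label{sec:linear}

\subsection{An operator calculus}

A distribution $K(x,v)$ supported in the solid past cone defines the causal operator
\[
 Ku(x)=\int K(x,v)\,u(\exp_xv)\,d^4v .
\]
Let $\cS^j$ be the space of finite sums
\[
 a\,\sigma^{-2-j}+\sum_la_l\,\sigma^{-1-j}\log^l\sigma
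\]
with amplitudes $a,a_l$. For $v^0<0$, we denote by $\disc$ the difference of the boundary values at $\sigma\pm i0$. A derivative in $x$ or $y$ maps $\cS^j$ to $\cS^{j+1}$. So does a wave operator, because $(\nabla\sigma)^2$ is a multiple of $\sigma$. The \emph{degree} of a kernel is its scaling degree at $v=0$ by power counting. Thus $v^I\sigma^{-i}\log^l\sigma$ has degree $2i-|I|$, and $\del^I\delta^4$ has degree $4+|I|$.

Let $\cK$ be the class of operators with kernel in $\disc\cS^0$ and $a(x,0)=0$. These kernels have degree at most $3$ and extend canonically to $v=0$. The only other operator that we need is
\begin{equation}\label{eq:ell}
 \ell\doteq\lim_{\eps\to0}(c_\eps-M_\eps),\qquad M_\eps(x,v)\doteq-\tfrac1{4\pi}\zeta(-v^0/\eps)\,\delta'(\sigma),\qquad c_\eps\doteq\int_0^1\zeta(s/\eps)\frac{ds}s .
\end{equation}
Its kernel is a Lorentz invariant distribution in $v$. On Minkowski space, $\ell$ is the retarded operator $\frac12\log(-\Box)$ plus a constant.

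Let $\Diff^j$ denote the operators of order at most $j$ built from frame derivatives and coefficients. We give $\Box=\Box_g$ the same weight as one derivative, and define
\begin{align*}
 \cD^j&\doteq\sum_{i\le j}\Diff^{j-i}\Box^i, & \cO^j&\doteq\cD^j+\ell\,\cD^j+\cK\cD^j,\\
 \cD^j_-&\doteq\sum_{i<j}\Diff^{j-i}\Box^i, & \cO^j_-&\doteq\cD^j_-+\ell\,\cD^j_-+\cK\cD^j .
\end{align*}
Products of classes stand for finite sums of products. Operators in $\cO^j_-$ have degree at most $2j+3$. The classes do not change if $\Box$ or $\ell$ is defined with a connection instead of componentwise. An operator in $\cO^j$ whose kernel is supported at $v=0$ lies in some $\Diff^i$, as one sees by pairing the kernel with monomials.

\begin{proposition}\label{prop:calculus}
\begin{enumerate}
\item[(a)] Every element of $\disc\cS^j$ is, off the diagonal, the kernel of an operator in $\cO^j$. This operator can be constructed covariantly and without raising the degree.
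\item[(b)] For $Q\in\Diff^1$ and $K\in\cK$, the operators $QK$ and $[Q,\ell]$ lie in $\cK\,\Diff^1$. The operators $\Box K$ and $[\Box,\ell]$ lie in $\cO^1_-$. Hence $\cD^i\cO^j\subset\cO^{i+j}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The case $j=0$ is the definition of $\ell$ and $\cK$. Let $\hat\Box$ be the wave operator of $\hat g_x$ in $y$, so that $\hat\Box\sigma$ is close to $4$. For $i\ge3$ and $f=\sigma^{1-i}\log^l\sigma$ we have
\[
 \hat\Box f=(i-1)(2i-\hat\Box\sigma)\,\sigma^{-i}\log^l\sigma
\]
up to lower powers of the logarithm. With $a'=a/((i-1)(2i-\hat\Box\sigma))$, and up to such terms,
\begin{equation}\label{eq:reduction}
 a\,\sigma^{-i}\log^l\sigma=\hat\Box(a'f)-2\hat\nabla^c(f\hat\nabla_ca')+f\,\hat\Box a' .
\end{equation}
Integration by parts lowers $j$ by one at the price of a factor in $\cD^1$.

This leaves the terms $a\sigma^{-2}\log^l\sigma$ in $\cS^1$. If $a(x,0)=0$, write $a=v^ca_c$ and note that $v^c\sigma^{-2}\log^l\sigma$ is a derivative of $\sigma^{-1}$ times a polynomial in $\log\sigma$. Otherwise use
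\[
 \hat\Box(\sigma^{-1}\log^{l+1}\sigma)=-2(l+1)\sigma^{-2}\log^l\sigma,
\]
which holds up to terms of the type just treated and lower powers of the logarithm.

(b) The first claim follows by differentiating at fixed $v$, since $d_x(\exp_xv)$ is the identity at $v=0$. Consequently $\Box K$ and $[\Box,\ell]$ have degree at most $5$. Off the diagonal their kernels lie in $\disc\cS^1$. By (a), they differ from an element of $\cO^1_-$ by a differential operator of degree at most $5$, that is, of first order.
\end{proof}

\subsection{Energy estimates}\label{sec:energy}

Let $t_*\doteq A\log\theta$, with a constant $A$ to be fixed later. We work on $t\le t_*+2$, with functions that vanish for $t\le0$ and have bounded derivatives of all orders. Exponentials in $t$ are then bounded by powers of $\theta$. For $k\ge0$ we set
\[
 \|u\|\doteq\sum_{|I|\le k}\Theta^{-|I|}\sup_{t,\x_0}\ e^{-\lambda t+\mu e^{-\delta t}}\big\|e^{-|\x-\x_0|}\del^Iu(t)\big\|_{L^2},\qquad\Theta\doteq\mu\,\theta^{1+1/(k+1)} .
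\]
Let $\|u\|_+$ be the sum of the norms of $u$ and of its frame derivatives.

\begin{proposition}\label{prop:estimates}
Let $\cA=a_0+a_1\ell$ with numbers $a_0\in\R$, $a_1>0$. Let $c$ be a coefficient and $K\in\cK$. For large $\lambda$, any $k$, and $\mu\ge\mu(k,\lambda)$, the operator $\cA$ is bijective and
\begin{gather*}
 \|cu\|\le C\|u\|,\qquad\|Ku\|\le C\lambda^{-1}\|u\|,\qquad\|u\|_+\le C\lambda^{-1}\|\Box u\|,\\
 \|\ell u\|\le C\|u\|^{1/2}\|u\|_+^{1/2},\qquad\|u\|+\|\ell u\|\le C\|\cA u\| .
\end{gather*}
The constant $C$ and the threshold for $\lambda$ are independent of $k$, and $C$ is independent of $\lambda$.
\end{proposition}

\begin{proof}
First let $k=0$. The first estimate is trivial, and the third is the standard energy estimate.

Write $Ku(t)=\int^tK(t,s)u(s)\,ds$. Rescale space by $e^{-s}-e^{-t}$. By Proposition~\ref{prop:normal}, a multiple of $\sigma$ then becomes $C^n$ close to $|\x-\y|^2-1$, uniformly in $t$ and $s$. Kernels conormal to its zero set, and no more singular than $\delta'$, are Fourier integral operators of order zero associated with a local canonical graph. Such operators are bounded on $L^2$, with a bound involving finitely many derivatives \cite[Thm.~25.3.1]{Hoermander}. For $t-s\le1$, the rescaling of $\sigma^{-i}$ gives a factor $(t-s)^{3-2i}$, and an amplitude vanishing at $v=0$ gives another factor $t-s$. Hence
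\begin{equation}\label{eq:fixedtime}
 \|K(t,s)\|\le Ce^{C(t-s)},
\end{equation}
which implies the second estimate.

Now consider the scalar operator $V(t,s)\doteq\frac14\tr U(t,s)$, with the trace taken over spinor indices. By unitarity, its norm on the weighted $L^2$ space is at most $e^{C(t-s)}$, with prefactor one. Its kernel is read off from \eqref{eq:hadamard}. The leading term is that of $\cos((t-s)\sqrt{-\Delta})$ on Minkowski space, namely $-\frac{t-s}{4\pi}\delta'(\sigma)$. The corrections are of the forms $O(v^2)\delta'(\sigma)$, $O(1)\delta(\sigma)$ and $O(1)$. Since also $-v^0=t-s+O(v^2)$, we obtain
\begin{equation}\label{eq:Meps}
 M_\eps u(t)=\int_0^\infty\zeta(s/\eps)\,V(t,t-s)\,u(t-s)\,\frac{ds}s+K_\eps u(t),
\end{equation}
where $K_\eps$ satisfies \eqref{eq:fixedtime} uniformly in $\eps$. By Duhamel's formula, $V(t,t-s)u(t-s)-u(t)$ has norm at most $C\min(\|u\|,s\|u\|_+)$ for $s\le1$. This gives the fourth estimate.

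For $\eps<1/\lambda$, \eqref{eq:Meps} also gives
\begin{equation}\label{eq:accretive}
 \|M_\eps\|\le c_\eps-\log\lambda+C .
\end{equation}
So for large $\lambda$ the operator $a_0+a_1(c_\eps-M_\eps)$ is inverted by a Neumann series, with a bound independent of $\eps$.

For $k>0$ we apply $\del^I$, at fixed $v$ in the case of $K$ and $M_\eps$. Apart from the original operator acting on $\del^Iu$, there are two kinds of terms. For $M_\eps$, the amplitudes of both kinds vanish at $v=0$.

Terms of the first kind contain derivatives of $u$ of the same order. By \eqref{eq:J}, they obey \eqref{eq:fixedtime} with an extra factor $C_ke^{-\delta s}$. Likewise, the top order part of $[\del^I,\Box]$ consists of $O(e^{-\delta t})$ times frame derivatives of $\del^Ju$ with $|J|=|I|$. Because of the weight $\exp(\mu e^{-\delta t})$, these terms contribute $O(C_k/\mu)$.

Terms of the second kind contain $j\ge1$ fewer derivatives of $u$. By interpolation, their amplitudes are $O(\theta^{j+1/(k+1)}R^C)$. By the choice of $\Theta$ they also contribute $O(C_k/\mu)$.

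Hence all estimates persist, including \eqref{eq:accretive}. The bounds are uniform in $\eps$ for every $k$, so we may let $\eps\to0$ by the Arzel\`a--Ascoli theorem. This gives the bijectivity of $\cA$ and $\|u\|\le C\|\cA u\|$. The bound on $\ell u$ follows from $a_1\ell=\cA-a_0$.
\end{proof}

Put $\|u\|_\ell\doteq\|u\|+\|\ell u\|$. Apply the energy estimate to $u$ and to $\ell u$, and absorb the commutators of Proposition~\ref{prop:calculus}(b). This gives $\|Qu\|_\ell\le C\lambda^{-1}\|\Box u\|_\ell$ for $Q\in\Diff^1$. Applying this to $u$, to $\Box u$ and to the frame derivatives of $u$, we get $\|Qu\|_\ell\le C\lambda^{-1}\|\Box^2u\|_\ell$ for $Q\in\cD^2_-$. The same holds for the norm $\|\cdot\|$. Therefore
\begin{equation}\label{eq:lower}
\begin{aligned}
 \|Qu\|&\le C\|\cA\Box^2u\| &&\text{for }Q\in\cO^2,\\
 \|Qu\|&\le C\lambda^{-1}\|\cA\Box^2u\| &&\text{for }Q\in\cO^2_-,\\
 \|Qu\|&\le C\lambda^{-1}\|\Box^2u\| &&\text{for }Q\in\cO^2_*\doteq\cD^2_-+\cK\cD^2+\cO^1 .
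\end{aligned}
\end{equation}
In the last line we used $\|\ell u\|\le C\|u\|_+$. In particular, every operator in $\cA\Box^2+\cO^2_-$ is inverted by a Neumann series which converges for all $k$, with one and the same $\lambda$. As $\Theta^k\le C_k\theta^{k+1}$, the inverse maps sources $\preceq1$ to solutions $\preceq\theta^C$.

\subsection{The structure of the response}

Covariance and conservation imply, for $X$ vanishing in the past,
\begin{equation}\label{eq:ward}
 L(\Lie_Xg)=\Lie_X\cE,\qquad\dv Lh=\cB(\cE,h),
\end{equation}
where $\cB$ is a bilinear differential operator of first order. A priori, the kernel of $L$ only lies in $\disc\cS^4$, which is two orders more than $\Box^{-2}$ can compensate. The next result locates the excess.

\begin{proposition}\label{prop:structure}
There are numbers $a_0\in\R$ and $a_1>0$ such that, with $\cA=a_0+a_1\ell$, for all symmetric tensors $h$ and functions $\varphi$,
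\begin{equation}\label{eq:structure}
 L(h+\varphi g)=E(h,\varphi)+\cP F(h,\varphi)+\cC\dv h ,
\end{equation}
where $\cC\in\cO^2+\cP\cO^1$ and
\begin{align*}
 E(h,\varphi)&\in(\cA\Box^2+\cO^2_-)h+\cO^2_*\varphi,\\
 F(h,\varphi)&\in\cO^1h+(-3\beta\Box+\Diff^1+\R\,\ell)\varphi .
\end{align*}
\end{proposition}

\begin{proof}
\emph{The kernel on $h$.} By the third fact in Section~\ref{sec:ivp}, the kernel of $L$ off the diagonal is a multiple of the discontinuity of
\[
 \Xi_{abc'd'}=\tr\big[\gamma_{(a}\overleftrightarrow\nabla_{b)}\,W(x,y)\,\gamma_{(c'}\overleftrightarrow\nabla_{d')}\,W(y,x)\big].
\]
Here primed indices refer to $y$, and both factors have the form \eqref{eq:hadamard}. The bilinear expression is conformally covariant, so we may compute with $\hat g_x$. We have $\nabla_{c'}\sigma=v_{c'}$, and $\nabla_a\sigma=-v_a$ modulo $\sigma$. The terms that do not lie in $\cS^2$ are of three types.
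\begin{enumerate}
\item Both factors contribute $u\slashed v$, and neither of these is differentiated. Modulo $\sigma$, the trace is a multiple of $v_av_{c'}$. We get a multiple of $v_av_bv_{c'}v_{d'}\sigma^{-6}$, and terms of order $\sigma^{-5}$ with a factor $v_{c'}$ or $v_{d'}$.
\item In any other term in which $\nabla_{d'}$ acts on $\sigma$, there is a factor $v_{d'}$. The singularity is at worst $\sigma^{-5}$ or $\sigma^{-4}\log\sigma$.
\item Both factors contribute $u\slashed v$, the derivative $\nabla_b$ acts on $\sigma$, and $\nabla_{d'}$ acts on one $u\slashed v$. These terms contain $v_b\sigma^{-5}$. If $\nabla_{d'}$ leaves $\slashed v$ unchanged, then $\slashed v\gamma_a\slashed v=2v_a\slashed v-2\sigma\gamma_a$ yields a factor $v_a$. Otherwise it replaces $v$ by a vector $p$ with $p\cdot v=v_{d'}$, and
\[
 \tr(\gamma_a\slashed p\gamma_{c'}\slashed v)=4(p_av_{c'}+p_{c'}v_a-\eta_{ac'}v_{d'}).
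\]
So each such term contains $v_av_b$ or a primed $v$.
\end{enumerate}
A factor $v$ in front of a power of $\sigma$ can be traded for a derivative. For the leading term we first extract $\nabla_a\nabla_b$, and the errors of order $\sigma^{-5}$ still contain a primed $v$. We arrive at
\[
 \Xi\in\cS^2+\nabla_a\nabla_b\cS^1+\nabla_{(c'}\big[\cS^2+\nabla_a\nabla_b\cS^1\big]_{d')} .
\]
As $\Box\cS^1\subset\cS^2$, we may replace $\nabla_a\nabla_b$ by $\cP$. The conformal factors and the change of connection do not affect this form. By Proposition~\ref{prop:calculus}, $L$ agrees off the diagonal with an operator in
\begin{equation}\label{eq:class}
 \cO^2+\cP\cO^1+(\cO^2+\cP\cO^1)\dv .
\end{equation}

\emph{The kernel on $\varphi$.} By the Dirac equation, the trace of $\Xi$ over $c'd'$ is a multiple of $m\tr[\gamma_{(a}\overleftrightarrow\nabla_{b)}W(x,y)W(y,x)]$. The product of the two leading terms is odd in the Clifford algebra, so its trace vanishes. As $b(x,0)$ is scalar, the kernel is the discontinuity of
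\[
 \mathrm{const}\cdot m^2v_av_b\,\sigma^{-4}+O(v^3)\,\sigma^{-4}+a\,\sigma^{-3}\log\sigma+\cS^1 .
\]
The first term gives a multiple of $\cP\ell$ modulo $\cO^1$. In the second we apply \eqref{eq:reduction} twice. The terms of weight two then carry at most two derivatives of the amplitude, so they lie in $\cK\cD^2$. In the third, the terms of weight two have kernels $\sigma^{-1}\log^l\sigma$. Hence the operator lies in $\R\,\cP\ell+\cO^2_*$.

\emph{The local terms.} Both on $h$ and on $\varphi$, $L$ differs from the operator just constructed by a differential operator $Q$.

To find its leading terms, test $L$ at $x$ with $h(\cdot/s)$ in normal coordinates of $g$, and rescale by $s$. The metric becomes $\eta+O(s^2)$, the mass becomes $sm$, and the remainder $w$ becomes $O(s^2\log s)$. We use Remark~\ref{rem:local} and the scaling law of $T$. They show that, up to terms of degree $6$, the kernel of $L$ at $x$ equals that in the Minkowski vacuum of mass $m$. This is Lorentz invariant. To the same accuracy, the passage to the coordinates $v$ adds a covariant term that is linear in the covector $\mathsf n\doteq dt$.

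Our construction is covariant and does not raise the degree. Its input is $\hat g_x=\eta+O(v^2)$, the conformal factor $1+\mathsf n\cdot v+O(v^2)$, and $u=u_0+O(v^2)$, $b=b_0m+O(v)$. So its terms of degree $8$ and $7$ are also covariant expressions in $\mathsf n$ and $m$.

It follows that $Q$ has order at most four, with a universal Lorentz invariant principal part. Its third order part is invariant and linear in $(\mathsf n,m)$. There is no term with $m$, as there are no invariant tensors of odd rank. Consider an invariant contraction of order three or four.
\begin{itemize}
\item If a derivative is contracted with $h$, the term belongs to $\cC\dv$.
\item Otherwise, if it contains $\nabla_a\nabla_b$ with both free indices, it lies in $\cP\cD^1+\cD^2$.
\item In all remaining cases it contains $\Box^2$ at order four and $\Box$ at order three, so it lies in $\cD^2$.
\end{itemize}
The terms of order two lie in $\cD^2_-$.

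The functions in front of the derivatives in $Q$ are coefficients. Condition (i) follows from Remark~\ref{rem:local} and Proposition~\ref{prop:memory}, by testing with cut-off polynomials in Hubble units. For (ii), test with cut-off polynomials in $(t,\x)$. These are Gaussian up to a Lie derivative, so their images are regular by Proposition~\ref{prop:tame}(b) and \eqref{eq:ward}. Thus $Q$ also lies in \eqref{eq:class}.

\emph{The principal part.} The terms of degree $8$ in \eqref{eq:structure} form the linearization of $\alpha B+\beta I-\kappa\omega(T)$ at the massless Minkowski vacuum. By invariance, those of $E$ are
\[
 (a_0+a_1\ell)\Box^2h+g\big((a_2+a_3\ell)\Box^2\tr h+a_4\Box^2\varphi\big).
\]
In flat space $\dv\cP=0$. Conservation for transverse $h$ thus forces $a_2=a_3=a_4=0$. The variation of $\cR$ under $\varphi\eta$ is $-3\Box\varphi$, and the trace anomaly has no term $\Box\cR$. This fixes the term $-3\beta\Box\varphi$ in $F$.

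For the sign of $a_1$, take $h$ homogeneous and traceless, cf.\ \cite{Horowitz}. By positivity and scale invariance, the spectral density of $T_{ij}$ is $cE^4$ with $c>0$. Modulo polynomials, the Laplace transform of the response is then
\[
 \int_0^\infty\frac{cE^4\,dE^2}{E^2+z^2}=-2c\,z^4\log z .
\]
Hence $a_1$ is a positive multiple of $\kappa$.
\end{proof}

\subsection{Gauge fixing}

We will solve $E=f$ together with the nonlocal gauge condition $F=0$. The propagation of the remaining condition $\dv h=0$ rests on a cancellation.

\begin{proposition}\label{prop:cancel}
Let $\cM\in\cO^j$ for some $j$. Assume that $\cM\dv$ lies in $\cO^3$ and has degree at most $8$, or that $\cP\cM$ lies in $\cO^4$ and has degree at most $9$. Then $\cM\in\cO^2_-$.
\end{proposition}

\begin{proof}
On the most singular terms of the kernel, the composition acts by $a_{c'}\mapsto v_{(c'}a_{d')}$ or by $a\mapsto v_av_b\,a$. Both maps are injective for $v\ne0$. If $j>2$, the amplitude of $\sigma^{-2-j}$ must therefore vanish on the past light cone. So must those of $\sigma^{-1-j}\log^l\sigma$ for $l\ge1$, in descending order of $l$. By Proposition~\ref{prop:normal}(c), the kernel lies in $\disc\cS^{j-1}$.

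Iterating, we find $\cM\in c\,\ell\,\Box^2+Q+\cO^2_-$, with a coefficient $c$ and a differential operator $Q$. At nonzero covectors, the principal symbol of $\dv$ is surjective and that of $\cP$ is injective. The bound on the degree thus gives $c=0$ and $Q\in\Diff^3$.

Now test with $e^{i\mu\vartheta}a$, where $a$ has small support and $\vartheta$ solves the eikonal equation. By Proposition~\ref{prop:estimates}, operators in $\cO^i$ map this to $O(\mu^{i+1/2})$ in $L^2$. But $Q\dv$ has order four and lies in $\cO^3$, or $\cP Q$ has order five and lies in $\cO^4$. Hence the principal symbol of $Q$ vanishes on null covectors. It is then divisible by that of $\Box$, so $Q\in\cD^2_-$.
\end{proof}

\begin{proposition}\label{prop:finite}
Let $\cE(g)\preceq\nu$. There is a causal linear map $\cG$ on $t\le t_*+2$ with the following property. If $f\preceq1$ is conserved and vanishes for $t\le0$, then $\cG f$ is Gaussian and
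\[
 \cG f\preceq\theta^C,\qquad L\cG f-f\preceq\theta^C\nu .
\]
If $\nu=0$, then also $\cG Lh=h$ for all Gaussian $h$ vanishing for $t\le0$.
\end{proposition}

\begin{proof}
The system $E(h,\varphi)=f$, $F(h,\varphi)=0$ is equivalent to $E=f$, $\Box F=0$. This has the form
\begin{equation}\label{eq:system}
 (\cA\Box^2+\cO^2_-)h+\cO^2_*\varphi=f,\qquad(-3\beta\Box^2+\cO^2_*)\varphi+\cO^2h=0 .
\end{equation}
Take $\cA\Box^2h$ and $\Box^2\varphi$ as unknowns. By \eqref{eq:lower}, and as $\beta\ne0$, the system is an invertible triangular one up to $O(\lambda^{-1})$. So it has a unique solution, and $h,\varphi\preceq\theta^C$.

Put $\tilde h=h+\varphi g$. Then $L\tilde h=f+\cC\dv h$, and \eqref{eq:ward} gives
\begin{equation}\label{eq:constraint}
 (\dv\cC)\dv h=\cB(\cE,\tilde h)\preceq\theta^C\nu .
\end{equation}
To invert $\dv\cC$, take the divergence of \eqref{eq:structure} for arbitrary $h$ and $\varphi=0$. As $\dv\cP\in\Diff^1$, we find
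\[
 (\dv\cC+\cA\Box^2)\dv\ \in\ [\cA\Box^2,\dv]+\Diff^1\cO^2_-+\Diff^1\cO^1 .
\]
By Proposition~\ref{prop:calculus}(b), the right hand side lies in $\cO^3$ and has degree at most $8$. So $\dv\cC\in-\cA\Box^2+\cO^2_-$ by Proposition~\ref{prop:cancel}, and \eqref{eq:constraint} yields $\dv h\preceq\theta^C\nu$.

There is a unique $X$ vanishing for $t\le0$ such that $\cG f\doteq\tilde h-\Lie_Xg$ is Gaussian. It is found by integration in $t$. By \eqref{eq:ward}, the additional error is $\Lie_X\cE\preceq\theta^C\nu$.

Now let $\cE=0$ and let $\tilde h$ be arbitrary. For a function $\xi$ and a vector field $Y$, put
\[
 h=\tilde h-2\cP\xi+\Lie_Yg-g\dv Y,\qquad\varphi=2\Box\xi+\dv Y .
\]
Then $h+\varphi g=\tilde h+\Lie_{\nabla\xi+Y}g$. Let $\cM\xi\doteq F(-2\cP\xi,2\Box\xi)$. From $L(\Lie_{\nabla\xi}g)=0$ we get
\[
 \cP(\cM-2\cA\Box^2)\in2[\cA\Box^2,\cP]+\cO^2_-\Diff^2+\cC\,\Diff^1 .
\]
This lies in $\cO^4$ and has degree at most $9$, so $\cM\in2\cA\Box^2+\cO^2_-$. Moreover, $\dv h=\dv\tilde h+\Box Y$ up to first order operators on $(\xi,Y)$. Hence
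\[
 \cA\Box\dv h=0,\qquad\tfrac12F(h,\varphi)=0
\]
is a system of type $\cA\Box^2+\cO^2_-$ for $(\xi,Y)$, and so it is solvable. The resulting pair $(h,\varphi)$ has $\dv h=0$ and is the unique solution of \eqref{eq:system} with $f=L\tilde h$. Thus $\cG L\tilde h$ is the Gaussian representative of $\tilde h$.
\end{proof}

\section{Stability}\label{sec:stability}

\subsection{The homogeneous modes}\label{sec:modes}

Let $h=e^{zt}h_0$. For traceless $h_0$, the linearized Einstein operator at de Sitter spacetime is multiplication by $\frac12z(z+3)$, and $I$ contributes $12$ times as much. By conformal covariance, $B$ contributes $\frac12\tau^4\del_\tau^4$ with $\tau=e^{-t}$.

For $h_0=1$, the variation of $\cR$ is $3z(z+4)e^{zt}$. The trace of the classical part of \eqref{eq:sce} varies by $-(1+3\beta z(z+3))$ times this. By conservation, each diagonal spatial component is $(z+3)/(3(z+4))$ times the trace. Hence
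\begin{equation}\label{eq:p}
\begin{aligned}
 p_2(z)&=\tfrac12z(z+3)\big(1+12\beta+\alpha(z+1)(z+2)\big)+\kappa\,\pi_2(z),\\
 p_0(z)&=-z(z+3)\big(1+3\beta z(z+3)\big)+\kappa\,\pi_0(z),
\end{aligned}
\end{equation}
where the $\pi_j$ depend only on $m$ and vanish at $z=0$.

\begin{proposition}\label{prop:asymptotics}
For $\operatorname{Re}z\ge-1$ and $|z|\to\infty$, with $c=a_1/\kappa>0$,
\[
 \pi_2(z)=c\,z^4\log(z+2)+O(|z|^4),\qquad\pi_0(z)=O(|z|^{7/2}).
\]
\end{proposition}

\begin{proof}
The $\pi_j$ are Laplace transforms of the response kernel integrated over $\y$, as a function of $\tau=t_x-t_y$. We split it into parts supported in $\tau\le3$ and $\tau\ge2$.

In the first part, the terms of degree $8$ were found in the proof of Proposition~\ref{prop:structure}. They contribute $cz^4\log z+O(|z|^4)$ to $\pi_2$. They do not contribute to $\pi_0$, because in flat space a homogeneous perturbation of the lapse is pure gauge. The other terms have degree at most $7$. As $\sigma$ has nonvanishing spatial gradient on the cone, they integrate to a function $O(\tau^{-9/2})$ for $\tau>0$. This is extended to $\tau=0$ by subtracting Taylor polynomials of order three, up to derivatives of $\delta(\tau)$ of at most that order. The transform is $O(|z|^{7/2})$.

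For the second part, consider the change of the two-point function caused by a homogeneous perturbation concentrated at $t=0$. It is an integral over $\y$ of products $W^\pm(x,y)W^\mp(y,x')$, with one derivative. Both factors have the same sign of the frequency at $y$, and the integration forces their spatial momenta to be opposite. So the result is singular only if $x$ and $x'$ lie on opposite light rays from one point. At $t=t'=2$ it is therefore smooth for $|\x-\x'|\le1$. This region determines it near the diagonal at all later times. By the proof of Proposition~\ref{prop:memory}, the kernel is $O(e^{-3\tau})$, and its transform is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:modes}]
In $\operatorname{Re}z\ge0$ and $|z|\ge1$,
\[
 \frac{p_2(z)}{z^4}=\frac\alpha2+\kappa c\log(z+2)+O(|z|^{-1}+\kappa),\qquad\frac{p_0(z)}{z^4}=-3\beta+O(|z|^{-1}+\kappa).
\]
The logarithm has positive real part. So for small $\kappa$ there are no zeros outside a fixed disc. On this disc, $p_j(z)/z$ converges uniformly to its classical part as $\kappa\to0$. By \eqref{eq:p}, that part is $\pm(z+3)$ times a quadratic polynomial with positive coefficients. Hence all its zeros have negative real part.
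\end{proof}

From now on we assume mode stability. By Proposition~\ref{prop:asymptotics} we can fix $\delta$ such that $z/p_j(z)$ is holomorphic and $O((1+|z|)^{-3})$ for $\operatorname{Re}z\ge-2\delta$. It is then the Laplace transform of a causal kernel that is $O(e^{-2\delta t})$. This kernel determines $\del_th$ from the spatial part of $\cN h$. So that part has a causal inverse, which we denote by $\cN^{-1}$, and
\begin{equation}\label{eq:Ninv}
 f\preceq1\quad\Longrightarrow\quad\cN^{-1}f\preceq\theta^C .
\end{equation}

\subsection{Existence}\label{sec:existence}

After a time of order $\log\theta$, all frequencies up to $\theta$ have left the horizon. Until then we can afford exponential growth, and afterwards $\cN$ is a good approximation to $L$.

\begin{proposition}\label{prop:global}
Let $\cE(g)\preceq\nu$, and let $f\preceq1$ be conserved and vanish for $t\le0$. For every $N$ there is a Gaussian $h$, vanishing for $t\le0$, with
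\[
 h\preceq\theta^C,\qquad Lh-f\preceq\theta^C\nu+\theta^{-N}.
\]
The exponent $C$ does not depend on $N$.
\end{proposition}

\begin{proof}
By \eqref{eq:Ninv} and Proposition~\ref{prop:tame}(c), the operator $(L-\cN)\cN^{-1}$ gains a factor $\theta^{C-\delta A/2}$ on sources supported in $t\ge t_*=A\log\theta$. This exponent $C$ does not depend on $A$. We fix $A$ such that the factor is at most $\theta^{-1}$.

Let $h_0\doteq\zeta(t_*+2-t)\cG f$. Then $f-Lh_0\preceq\theta^C$. By causality, it is $\preceq\theta^C\nu$ on $t\le t_*+1$. Let $f_1$ be the spatial part of $\zeta(t-t_*)(f-Lh_0)$. Define $h_j\doteq\cN^{-1}f_j$, and let $f_{j+1}$ be the spatial part of $(\cN-L)h_j$. For $h=h_0+\dots+h_j$, the error $\varrho=Lh-f$ has spatial part $\preceq\theta^C\nu+\theta^{C-j}$.

By \eqref{eq:ward}, $\dv\varrho\preceq\theta^C\nu$. In the gauge \eqref{eq:metric}, this is a triangular system of ordinary differential equations for $\varrho_{0i}$ and then $\varrho_{00}$. Its operators are $\del_t+4+O(\eps_0)$ and $\del_t+3+O(\eps_0)$, and the initial values vanish. So these components obey the same bound, with a larger $C$. Now take $j$ large.
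\end{proof}

To smooth the corrections, take a Schwartz function $\phi$ on $\R^4$, supported in $t\ge0$, with integral one and vanishing higher moments. Let $J_\theta$ be the convolution with $\theta^4\phi(\theta x)$, cut off smoothly at $|x|\sim1$. It preserves the vanishing for $t\le0$, and
\[
 \|J_\theta h\|_{d+k}\le C_k\theta^k\|h\|_d,\qquad\|(1-J_\theta)h\|_d\le C_k\theta^{-k}\|h\|_{d+k} .
\]

Let $g$ be $\theta$-admissible, agree with a datum for $t\le0$, and satisfy $|\cE(g)|_0\le\theta^{-N}$. By Proposition~\ref{prop:tame}(b) and interpolation, $\cE(g)\preceq\theta^{1-N}$. Extended by zero to $t<0$, it is smooth and conserved. Proposition~\ref{prop:global} provides $h$ with
\[
 h\preceq\theta^{C-N},\qquad Lh+\cE(g)\preceq\theta^{C-2N}.
\]
Put $\theta'\doteq\theta^{3/2}$ and $g'\doteq g+J_{\theta'}h$. The norm $\|(1-J_{\theta'})h\|_d$ is smaller than any power of $\theta$. By Proposition~\ref{prop:tame}(a), $|\cE(g')|_0\le C_N\theta^{C-2N}$. Hence there is $N_0$ such that, for $N\ge N_0$ and $\theta$ above a threshold $\theta(N)$,
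\begin{equation}\label{eq:step}
 \|h\|_d\le\theta^{-3N/4},\qquad|\cE(g')|_0\le\theta'^{-N-1}.
\end{equation}

Now consider a sequence of data with $\mathrm{dist}_k\to0$ for every $k$. It forms a bounded set. Extend each $q-1$ linearly \cite{Seeley} to a function vanishing for $t\ge1$, and call the resulting metric $g_0$. By \eqref{eq:memory} and \eqref{eq:constant}, $|\cE(g_0)|_0\to0$ along the sequence. So for any large $\theta_0$, all but finitely many of the data satisfy $|\cE(g_0)|_0\le\theta_0^{-N_0}$.

For these we iterate the above step with $\theta_{j+1}=\theta_j^{3/2}$. We raise $N_j$ by one whenever $\theta_{j+1}\ge\theta(N_j+1)$, and keep it fixed otherwise. Then $N_j\to\infty$. By \eqref{eq:step},
\[
 \|q_{j+1}-q_j\|_{d+k}\le C_k\,\theta_{j+1}^k\,\theta_j^{-3N_j/4}.
\]
Thus $g_j$ is $\theta_j$-admissible, with $(A_k)$ determined by the bounded set and by $\phi$ alone. Moreover, $q_j$ converges in every norm $\|\cdot\|_k$. By Proposition~\ref{prop:tame}(a), the limit solves \eqref{eq:sce} for $t\ge0$. For large $\theta_0$, and far enough along the sequence, $\|q-1\|_d$ is as small as we wish.

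If no $k_0$ and $\eps_1$ as in Theorem~\ref{thm:main} existed, we could choose for each $k$ a datum with $\mathrm{dist}_k\le1/k$ that has no such solution. This sequence would contradict what we just showed. The existence statement follows.

\subsection{Uniqueness and asymptotics}

Let $g$ be the solution just found and $g+h$ another one on a finite interval. Assume that $h$ vanishes for $t\le t_0$, where $t_0\ge0$. For $t_1>t_0$, let $\eta(t_1)$ be the supremum of $|h|$ on $t\le t_1$. If $t_1$ is close to $t_0$, then $h$ is small in $C^{d+1}$ on this region, and we extend it linearly beyond $t_1$.

By causality and Proposition~\ref{prop:tame}(a), $\|Lh\|_{C^0}\le C\|h\|^2_{C^{d+1}}$ on $t\le t_1$. By Proposition~\ref{prop:finite}, $h=\cG Lh$, so that $\eta\le C\|Lh\|_{C^k}$ for a fixed $k$. All higher norms of $h$ and $Lh$ are bounded. Two interpolations thus give $\eta\le C\eta^{3/2}$, uniformly for $t_1$ near $t_0$. As $\eta(t_1)\to0$ for $t_1\to t_0$, it vanishes for some $t_1>t_0$. Hence $h=0$.

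The convergence of $q$ follows from $\|q-1\|_k<\infty$. As $\del_tq$ is small, the metric $e^{2t}q$ increases with $t$. So the derivative of $t$ along a future directed causal geodesic does not increase, and such a geodesic stays in a compact set for bounded affine parameter. This proves completeness.

For the last claim, apply \eqref{eq:memory} to $r_n$ with $n$ arbitrary, see Remark~\ref{rem:local}. Replacing $q_{s,\x}$ by $q_\infty(\x)$ and the initial time by $-\infty$ causes an error $O(e^{-\delta t})$. The result is the remainder of the Bunch--Davies state for the constant metric $q_\infty(\x)$. This completes the proof of Theorem~\ref{thm:main}.

\appendix

\section{Normal coordinates}\label{app:normal}

\begin{proof}[Proof of Proposition~\ref{prop:normal}]
(a) With $\tau=e^{-t}$, the metric $\hat g_x$ is a constant multiple of $-d\tau^2+q$. Its Christoffel symbols are $\tau^{\delta-1}\Gamma(t,\x)$. Here $\Gamma$ is $O(\eps_0)$ in $C^{d-1}$, and each further derivative costs a factor $\theta$.

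Let $\rho\,p(s)$ be the velocity of $s\mapsto\exp_x(sv)$, for $0\le s\le1$. Then $p(0)$ is a symbol, and
\[
 p(s)=p(0)-\int_0^s\rho\,\tau(s')^{\delta-1}\,\Gamma(y(s'))\big(p(s'),p(s')\big)\,ds' .
\]
On the straight line, $\tau(s)$ equals $\tau_0(s)=(1-s)e^{-t_x}+s\rho\ge s\rho$. Hence
\[
 \int_0^1\rho\,\tau_0(s)^{\delta-1}ds\le\rho^\delta/\delta .
\]
In general, $\tau(s)/\tau_0(s)-1$ is $s\rho/\tau_0(s)$ times an average of a component of $p-p(0)$. The function $s\rho/\tau_0(s)$ and the derivatives of $\log\tau_0(s)$ under $\del_x$ and $R\del_v$ are symbols, uniformly in $s$. So for $\eps_0\ll\delta$ the equation is a contraction.

Differentiating it, we find by induction that $\rho^{-\delta}(p-p(0))$ is a symbol. The highest derivative always enters through the same contraction, and the symbol bounds are preserved under products and the chain rule. Integration in $s$ gives (a). The differential of $\exp_x$ is close to a constant invertible matrix on a convex domain, so the map is a diffeomorphism onto its image.

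(b) The same argument applies to parallel transport. So the radially parallel frame is $\del_a+Y_a$, where $\rho^{-\delta}Y_a$ is a symbol. The spin connection and the deviation of the mass from $m/R$ are $\rho^\delta R^{-1}$ times symbols. By the Gauss lemma, $Y_a\sigma=0$. A vector field with $Y^\mu v_\mu=0$ satisfies the radial gauge formula of Fock and Schwinger,
\[
 Y_\mu(v)=v^\nu\int_0^1s\,(\del_\nu Y_\mu-\del_\mu Y_\nu)(sv)\,ds .
\]
This expresses $Y_a$ through the $M_{\mu\nu}$, with factors of the required size.

(c) Away from $v=0$ we have $d\sigma\ne0$, and the claim is elementary. At $v=0$, each homogeneous part of the Taylor polynomial vanishes on the past light cone, so it is divisible by $\sigma$. The Taylor remainder vanishes to order $n$ and can be divided on dyadic shells, after a conic cut-off if only the past cone is concerned. These operations commute with $\del_x$.
\end{proof}

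\section{Construction of data}\label{app:data}

We start from the de Sitter solution for $t\le0$ and allow the equation to fail for $0\le t\le1$. A source in a time slab was used for the linearized problem in \cite{GMMPS}. In the nonlinear problem the source must be conserved with respect to the unknown metric, so we adjust it during the iteration.

\begin{proof}[Proof of Proposition~\ref{prop:data}]
We restrict to tensors that are $2\pi$-periodic and invariant under $\x\mapsto-\x$. All our constructions can be chosen to respect these symmetries.

First we solve $\dv f=j$ on each time slice. We take a Gaussian $f$ which is the sum of a multiple $\phi$ of the spatial metric and the traceless symmetrized gradient of a spatial vector field $Y$. For $q=1$, the time component of the equation determines $\phi$ algebraically. The spatial components form an elliptic system for $Y$, whose kernel and cokernel consist of constants. These are excluded by the reflection symmetry. By perturbation, we obtain for admissible metrics and $0\le t\le1$ a right inverse $\cI$ of $\dv$ that is local in time. It is bounded on $L^2$ of the torus, and its $j$-fold commutators with $\del$ have norm $O(\theta^j)$.

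Next we modify the Newton step, assuming $\cE(g)\preceq\nu$ only on $t\ge1$. Extend $-\cE(g)$ from there to $f'\preceq\nu$ vanishing for $t\le0$, and put $f\doteq f'-\cI\dv f'$. Then $f\preceq\theta^C\nu$ is conserved, and $\Sigma\doteq\cE(g)+f$ is supported in $0\le t\le1$. In \eqref{eq:system}, replace the source by $f+\cI\cB(\Sigma,\tilde h)$. The new term is bounded by $C\|\tilde h\|_+$, so the system remains solvable with the same estimates. Equation \eqref{eq:constraint} becomes
\[
 (\dv\cC)\dv h=-\cB(f,\tilde h),
\]
which is quadratically small. So is $\Lie_X\cE$ for $t\ge1$. The rest of Section~\ref{sec:existence} now applies, with errors measured on $t\ge1$.

To find a starting point, fix $\kk$ and let $\mathcal T$ be the space of tensors $y(t)\cos(\kk\cdot\x)e_\kk$ on de Sitter spacetime. They are conserved. By the spatial symmetries, $L$ and $\cG$ preserve $\mathcal T$, and $L=E(\cdot,0)$ on it. As in the proof of Proposition~\ref{prop:asymptotics}, the kernel of $L$ on $\mathcal T$ is locally bounded for $t>s$. As $s\to t$, it is asymptotic to a nonzero multiple of $(t-s)^{-5}$. So there is $h_0\in\mathcal T$, supported in $0<t<1$, such that $Lh_0$ does not vanish identically on $t>1$.

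Let $\zeta_\eta(t)\doteq\zeta(1+(t-1)/\eta)$ and $h_\eta\doteq\cG(\zeta_\eta Lh_0)$. Then $h_0-h_\eta$ solves the linearized equation for $t\ge1$. Suppose that it vanished there for all $\eta$. Then $h_\eta$ would be supported in $1-\eta\le t\le1$, and uniformly bounded by \eqref{eq:lower} with $k=0$. So $Lh_\eta\to0$ at each $t>1$, contradicting $Lh_\eta=Lh_0$. Summing over $\kk$, we obtain the required $h$ as the response to a source supported in $0\le t\le1$.

Apply Proposition~\ref{prop:global} to this source, with $\nu=0$. We get $h^\theta\preceq\theta^C$ which equals $h$ for $t\le t_*$ and satisfies $Lh^\theta\preceq\theta^{-N}$ on $t\ge1$. Put $\eps=\theta^{-2N/3}$ with $N$ large. By Proposition~\ref{prop:tame}(a), the metric with $q=1+\eps h^\theta$ has error at most $\theta^{-N}$ on $t\ge1$. Starting the iteration from it gives a smooth exact solution. By \eqref{eq:step}, the total correction is $O(\theta^{3k/2-3N/4})$ in $\|\cdot\|_{d+k}$. For $N$ large compared with $k$, this is $o(\eps)$. The claim about $\mathrm{dist}_k$ follows from Remark~\ref{rem:local}, after increasing $k$.
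\end{proof}

\end{document}
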